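\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\range}{\operatorname{range}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\h}{\mathbf h}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\sn}[1]{\left\lVert #1\right\rVert_{\sharp}}

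\title{Near-Optimal Matrix Completion\\ from Arbitrary Sampling Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider exact low-rank matrix completion when the set of observed positions is arbitrary. Algebraic theory describes which entries of a generic matrix such a pattern determines, but efficient algorithms have required the pattern to be random or specially structured. We show that, for matrices with independent random factors, the algebraic and computational limits agree on every pattern up to a polylogarithmic factor in the rank. Let an $n\times n$ matrix of rank $r$ have i.i.d.\ $\mu$-incoherent row and column factors and any condition number. Our algorithm solves polynomially many linear systems and nuclear norm programs. With high probability it recovers exactly every entry that the pattern determines for generic matrices of rank $\mu r\log^{C}n$. In particular, for every distribution on positions, $O(\mu nr\log^{C}n/\eta)$ samples give exact recovery outside a set of expected mass $\eta$. The proof reduces the pattern to weak expanders whose nodes may be already completed blocks, and builds a dual certificate on each by a golfing scheme that uses fresh rows and columns in place of fresh samples.
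\end{abstract}

\noindent{\small\textbf{Keywords.} matrix completion, deterministic sampling, completion matroid, nuclear norm minimization, expander decomposition, golfing scheme}

\section{Introduction}

In matrix completion one observes a matrix $X_\star\in\R^{n\times n}$ of rank $r$ on a set of positions $\Omega\subseteq[n]\times[n]$ and looks for a matrix $X$ with
\begin{equation}\label{eq:problem}
\operatorname{rank}X\le r,\qquad X_{ij}=(X_\star)_{ij}\quad\text{for }(i,j)\in\Omega .
\end{equation}

The case of a uniformly random $\Omega$ is now well understood. The line of work begun by Cand\`es and Recht \cite{CR} and continued in \cite{CT,Gross,Chen} has reached the optimal sample size $O(\mu nr\log n)$ for nuclear norm minimization on $\mu$-incoherent matrices \cite{Hariri,Yan}. Cai, Lu, and You \cite{CLY} obtained linear dependence on $n$ and $r$, up to logarithms, for Riemannian methods. In applications, however, $\Omega$ is seldom uniform. It has communities, uneven degrees, and regions that are never observed. Jain and Netrapalli \cite{JN}, for example, raise the problem of designing optimal algorithms for such sampling.

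Identifiability on an arbitrary pattern is described by a matroid \cite{SC,KTT}. For each rank $r$ there is a set $\cl_r(\Omega)$ of positions at which a generic rank-$r$ matrix is determined, up to finitely many choices, by its entries on $\Omega$. This description does not say how to solve \eqref{eq:problem}. We therefore ask \emph{whether, on every pattern, the entries that can be determined can also be computed efficiently.}

We prove that they can, at the cost of a polylogarithmic factor in the rank, when the factors of $X_\star$ are random and independent of the pattern. Our algorithm recovers $X_\star$ exactly on
\[
\cl_R(\Omega),\qquad R=\lceil\mu r\log^{C}n\rceil ,
\]
where $C$ is an absolute constant. If the factors have densities, no algorithm recovers any entry outside $\cl_r(\Omega)$.

\paragraph{Related work.}
Singer and Cucuringu \cite{SC} related completability to rigidity theory. Kir\'aly, Theran, and Tomioka \cite{KTT} developed the closure $\cl_r$, and Pimentel-Alarc\'on, Boston, and Nowak \cite{PBN} gave combinatorial conditions for finite and unique completability. Algorithms that propagate minors or merge fully observed blocks \cite{KTT,KW,BY} are efficient, but they need small complete or nearly complete subgraphs, which a pattern need not contain. Rank one is special, since connectivity then suffices.

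The closest algorithmic result is that of Bhojanapalli and Jain \cite{BJ}. They prove exact recovery on $d$-regular graphs with second singular value $O(\sqrt d)$, under a strong incoherence condition, when $d$ is at least of order $\mu^2r^2$. Exact recovery is also known when the sampling probabilities dominate the leverage scores \cite{CBSW} or are bounded below \cite{Kelner}. Results for more general patterns or distributions \cite{HSS,Foucart,Hazan} bound a weighted average error and do not give exact recovery. If the matrix and the pattern are both adversarial, finding a low-rank completion is conjecturally hard even under incoherence \cite{HMRW}.

Table~\ref{tab} summarizes the comparison. The earlier theorems concern a fixed matrix and restrict the pattern, whereas ours concerns a random matrix and allows every pattern. Under uniform sampling, their logarithmic factors are smaller than ours.

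\begin{table}[t]
\centering\small
\caption{Efficient exact completion. Logarithmic factors are omitted.}\label{tab}
\begin{tabular}{llll}
\toprule
Reference & Pattern & Matrix & Requirement\\
\midrule
\cite{Chen,Hariri,Yan,CLY} & uniformly random & incoherent & $\mu nr$ entries\\
\cite{CBSW} & random, by leverage & arbitrary & $nr$ entries\\
\cite{BJ} & regular, near-Ramanujan & strongly incoherent & $\mu^2nr^2$ entries\\
This paper & arbitrary & i.i.d.\ incoherent factors & identifiable in rank $\mu r$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Our contributions and proof strategy.}
The proof has a combinatorial part and an analytic part.

The combinatorial part treats completed blocks as the rigid bodies of a body-and-bar framework \cite{Tay}. A vertex or block with few constraints can be removed without affecting whether a target entry is determined in rank $R$. When nothing can be removed, the remaining structure is dense and contains a weak expander. Some nodes of this expander are single rows or columns, and others are parts of completed blocks.

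The analytic part shows that a weighted nuclear norm program completes every such expander. We use the golfing scheme of Gross \cite{Gross}, with a norm that plays the role of the sharp norm in \cite{CLY}. Since the pattern is fixed, no fresh samples are available. Each step instead moves the residual to a fresh layer of rows and columns, and cancels it there by a matrix-valued electrical flow. The residual that starts this process involves the polar factor of the matrix, which depends on all layers. An analytic interpolation splits it into pieces, each independent of a group of layers. This is what keeps the requirement linear in $r$ and free of the condition number.

\paragraph{Organization and notation.}
Section~\ref{sec:model} gives the model and the algorithm, and Section~\ref{sec:main} the main results. Section~\ref{sec:frame} derives them from two intermediate theorems, which are proved in Sections~\ref{sec:comb}--\ref{sec:cert}. The appendices contain the lower bound and the algorithmic details.

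We regard a set of positions as a bipartite graph whose vertices are rows and columns. The symbols $\norm\cdot$, $\norm\cdot_{\mathrm F}$, and $\norm\cdot_*$ denote the operator (or Euclidean), Frobenius, and nuclear norms. The singular values of $Z$ are $\sigma_1(Z)\ge\sigma_2(Z)\ge\cdots$, continued by zeros. Throughout, $n\ge3$.

\section{Problem Formulation and Algorithms}\label{sec:model}

\subsection{Problem setup}

The pattern $\Omega$ is fixed and arbitrary. The matrix follows a latent factor model.

\begin{assumption}[Independent incoherent factors]\label{ass}
We have $X_\star=U\Sigma V^T$, where $\Sigma\in\R^{r\times r}$ is fixed and invertible. The rows $u_i^T$ of $U$ are i.i.d., the rows $v_j^T$ of $V$ are i.i.d.\ and independent of $U$, and
\[
\E u_iu_i^T=\E v_jv_j^T=\Id,\qquad \norm{u_i}^2\le\mu r,\qquad\norm{v_j}^2\le\mu r .
\]
\end{assumption}

Isotropy is only a normalization, since second moments can be absorbed into $\Sigma$. The two laws are unknown, and they need not be centered or continuous. For instance, they may be uniform on the suitably scaled rows of the singular vector matrices of any $\mu$-incoherent matrix.

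Let $R\ge1$, and fix generic vectors $p_i,q_j\in\R^R$. To each position associate the linear form
\[
\ell_{ij}(\alpha,\beta)=\alpha_i^Tq_j+p_i^T\beta_j,\qquad \alpha_i,\beta_j\in\R^R,
\]
which is the derivative of the entry $p_i^Tq_j$. The \emph{rank-$R$ closure} of a set of positions $S$ is
\[
\cl_R(S)=\bigl\{e:\ \ell_e\in\operatorname{span}\{\ell_{e'}:e'\in S\}\bigr\}.
\]
This is the finitely completable closure of \cite{KTT}. A \emph{motion} of $S$ is a pair $(\alpha,\beta)$ on which all the forms indexed by $S$ vanish. Thus $e\in\cl_R(S)$ if and only if $\ell_e$ vanishes on every motion of $S$.

\subsection{Expanding systems and the convex step}

The algorithm has one integer parameter $K$, of order $\mu r$ up to logarithms. It finds expanders by the standard recursive use of Cheeger cuts \cite{KVV}, in the following form. Appendix~\ref{app:impl} contains a proof.

\begin{lemma}\label{lem:extract}
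Let $\phi=c_0/\log^2n$, where $c_0>0$ is a small absolute constant. Consider a graph with nonnegative edge weights of total $w\le n^4$, and with node demands $\delta_c\ge1$ such that $\sum_c\delta_c\le w/2$. In deterministic polynomial time one can find a nonempty induced subgraph in which each node $c$ has degree at least $\delta_c$, and whose normalized Laplacian has second eigenvalue at least $\phi$.
\end{lemma}

A \emph{system} consists of a bipartite graph $E\subseteq I\times J$ without isolated vertices, a partition of $I$ into \emph{left nodes}, and a partition of $J$ into \emph{right nodes}. Each node is declared either \emph{simple}, in which case it is a single vertex, or \emph{compound}. Let $E_c$ be the set of edges meeting the node $c$, let $d_c=|E_c|$, and let $d_i,d_j$ be the vertex degrees. If $m_{ab}$ edges join a left node $a$ to a right node $b$, put $W_{ab}=m_{ab}/\sqrt{d_ad_b}$. The system is \emph{expanding} if the following conditions hold.
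\begin{itemize}
\item[(E1)] Every simple node has $d_c\ge K$.
\item[(E2)] Every compound node has $d_c\ge K^2$, and no vertex, inside or outside $c$, lies on more than $d_c/K$ edges of $E_c$.
\item[(E3)] $\sigma_2(W)\le1-\phi$.
\end{itemize}
Write $m_{ib}$ for the number of edges between a row $i$ and a right node $b$. Conditions (E1) and (E2) give
\begin{equation}\label{eq:deg}
m_{ib}\le d_b/K,\qquad d_i\le |E|/K,
\end{equation}
and likewise for columns. In particular, $|I|,|J|\ge K$ and $|E|\ge K^2$.

Let $D=\diag(d_i)_{i\in I}$ and $D'=\diag(d_j)_{j\in J}$. Let $U_a$ and $V_b$ be the submatrices of $U$ and $V$ with rows in $a$ and $b$. The convex step is
\begin{equation}\label{eq:sdp}
\begin{aligned}
\min_{X\in\R^{I\times J}}\ &\norm{D^{1/2}XD'^{1/2}}_*\\
\text{subject to }\ &X_{ij}=(X_\star)_{ij}&&\text{for }(i,j)\in E,\\
&\range(X_{a,J})\subseteq\range(U_a)&&\text{for compound left nodes }a,\\
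&\range(X_{I,b}^T)\subseteq\range(V_b)&&\text{for compound right nodes }b.
\end{aligned}
\end{equation}
Each compound node will lie in a block that has already been completed, and the subspaces in \eqref{eq:sdp} will be read from those blocks.

\subsection{The reduction algorithm}

The algorithm is run separately for each target position $e$. It maintains a family $\Q$ of \emph{blocks} $Q=I_Q\times J_Q$ and a set $F$ of further positions. It stores a value at every position of $S=F\cup\bigcup_{Q\in\Q}Q$. Put $F^+=F\cup\{e\}$ and $\Delta=400K$. A vertex is \emph{shared} if it belongs to at least two blocks. A vertex of a block is \emph{anchored} if it is shared or meets more than $\Delta$ edges of $F^+$, and is \emph{light} otherwise.

\medskip
\noindent\textbf{Algorithm 1.} Start from $\Q=\varnothing$ and $F=\Omega$, and repeat the following. Remove from $F$ all positions lying in a block. If $e\in S$, return its value. Otherwise apply the first applicable rule below. If Rule 3 or 4 would delete $e$, stop and abstain.
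\begin{enumerate}
\item \emph{Absorb.} If a row outside a block $Q$ has at least $K$ edges of $F$ into $J_Q$, add it to $Q$. Fill it with the vector in the row space of the block that matches those entries. Treat columns in the same way.

\item \emph{Merge.} This rule applies if there are more than $K|\Q|/4$ pairs consisting of a block and one of its shared vertices. Suppose that rows account for at least half of the pairs; otherwise transpose. Let $h_i$ be the set of blocks containing row $i$. For every $i$, add weight $1/|h_i|$ between any two members of $h_i$. Apply Lemma~\ref{lem:extract} with demands $K/64$ to obtain $\Q'\subseteq\Q$. Let $I$ and $J$ be the unions of the row sets and column sets in $\Q'$. Compute the space of vectors in $\R^I$ whose restriction to each $I_Q$, $Q\in\Q'$, lies in the column space of that block. Extend every column of these blocks to a vector of this space, and replace $\Q'$ by the block $I\times J$.

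\item \emph{Drop a vertex.} If a vertex lies in no block and meets between $1$ and $\Delta$ edges of $F^+$, delete those edges.

\item \emph{Drop a block.} If a block has at most $K$ anchored vertices, and its light vertices meet at most $K\Delta$ edges of $F^+$, delete the block and those edges. Add to $F$ the positions joining its anchored rows to its anchored columns.

\item \emph{Solve.} Consider the vertices meeting $F$. Make a simple node of each one that lies in no block or meets more than $8K$ edges of $F$. Assign each remaining vertex to a block containing it. The rows assigned to a block form a compound node, and so do the columns. Apply Lemma~\ref{lem:extract} to the multigraph that $F$ induces on the nodes, with demands $K$ for simple nodes and $8K^2$ for compound nodes. Solve \eqref{eq:sdp} for the surviving edges $E$ and their endpoints $I,J$, and add the block $I\times J$.
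\end{enumerate}

Ties are broken by a fixed order. The sequence of rules, blocks, and systems depends only on $\Omega$, $e$, and $K$. It is therefore independent of the latent vectors.

\section{Main Results}\label{sec:main}

\subsection{Exact recovery on every pattern}

\begin{theorem}[Completion from an arbitrary pattern]\label{thm:main}
There are absolute constants $C_0$ and $C$ with the following property. Let $\Omega\subseteq[n]\times[n]$ be arbitrary, let Assumption~\ref{ass} hold, and set $K=\lceil\mu r\log^{C_0}n\rceil$. Let $R\ge\mu r\log^Cn$ be an integer. For every target, Algorithm 1 stops after at most $|\Omega|$ rules, and it abstains on no position of $\cl_R(\Omega)$. With probability at least $1-n^{-10}$, every value it returns equals the corresponding entry of $X_\star$.
\end{theorem}

The proof is in Section~\ref{sec:proofmain}. Each rule requires only linear algebra or one semidefinite program of polynomial size. If the entries of $X_\star$ are rationals with a known bound $L$ on their bit length, the computation is exact and takes $\operatorname{poly}(n,L)$ bit operations; see Appendix~\ref{app:impl}.

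\begin{corollary}[Gaussian factors]\label{cor:gauss}
Let $U$ and $V$ have independent standard Gaussian entries, and let $\Sigma$ be any fixed invertible matrix. If $\cl_R(\Omega)=[n]\times[n]$ for some $R\ge r\log^{C'}n$, where $C'$ is an absolute constant, then Algorithm 1 with a suitable $K$ recovers all of $U\Sigma V^T$ with probability at least $1-2n^{-10}$.
\end{corollary}

\begin{proof}
With probability at least $1-n^{-10}$, all $2n$ latent vectors have squared norm $O(r+\log n)$. Conditioned on this event they remain i.i.d.\ and rotation invariant. After rescaling they satisfy Assumption~\ref{ass} with $\mu=O(\log n)$.
\end{proof}

\subsection{Arbitrary sampling distributions}

The next consequence involves no matroid hypothesis.

\begin{corollary}[Distribution-free exact completion]\label{cor:pac}
Let Assumption~\ref{ass} hold, and let $\mathcal D$ be any distribution on positions, unknown to the algorithm. Let $\Omega$ consist of $m$ independent draws from $\mathcal D$, independent of $X_\star$. Then Algorithm 1 abstains on a set of expected $\mathcal D$-mass at most
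\[
\frac{2n\lceil\mu r\log^Cn\rceil}{m+1},
\]
and with probability at least $1-n^{-10}$ it returns every other entry exactly.
\end{corollary}

\begin{proof}
Let $R=\lceil\mu r\log^Cn\rceil$, and let $e_1,e_2,\dots$ be independent draws. The numbers $\Pr\{e_{t+1}\notin\cl_R(\{e_1,\dots,e_t\})\}$ are nonincreasing in $t$. Their sum over $0\le t\le m$ is the expected dimension of a space of linear forms in $2nR$ variables. Hence the last of them is at most $2nR/(m+1)$. Apply Theorem~\ref{thm:main} conditionally on $\Omega$.
\end{proof}

\subsection{Lower bound for every pattern}

The converse is a standard consequence of the algebraic theory \cite{KTT}. We include the argument in Appendix~\ref{app:lower}.

\begin{proposition}\label{prop:lower}
Suppose that the latent vectors have densities and that $e\notin\cl_r(\Omega)$. Then any function of the observed entries equals $(X_\star)_e$ with probability zero.
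\end{proposition}

For Gaussian factors, the positions that Algorithm 1 recovers thus contain $\cl_R(\Omega)$ with $R=\lceil r\log^{C'}n\rceil$, while those recoverable with unlimited computation are contained in $\cl_r(\Omega)$.

\section{Proof Framework: Reduction and Exact Recovery}\label{sec:frame}

If $K>n$, only Rule 3 is ever used, and $\cl_R(\Omega)=\Omega$ for $R\ge K$. We therefore assume $K\le n$. Set
\[
\eps=\sqrt{\mu r/K}\le(\log n)^{-C_0/2}.
\]
We write $a\lesssim b$, or $a=\tO(b)$, if $|a|\le b\log^{c}n$ for an absolute constant $c$ \emph{that does not depend on $C_0$}. The constant $C_0$ is chosen last, so that every quantity $\tO(\eps)$ below is smaller than any required negative power of $\log n$. An event holds \emph{with high probability} if it fails with probability at most $n^{-A}$, for an absolute constant $A$ that may be taken as large as needed. We intersect only $n^{O(1)}$ such events.

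We use the matrix Bernstein inequality \cite[Theorem~1.6]{Tropp} as follows. If $Z_j$ are independent centered matrices of size $n^{O(1)}$ with $\norm{Z_j}\le b$, then with high probability
\begin{equation}\label{eq:bern}
\Bigl\|\sum_jZ_j\Bigr\|\lesssim b+\Bigl\|\sum_j\E Z_jZ_j^T\Bigr\|^{1/2}+\Bigl\|\sum_j\E Z_j^TZ_j\Bigr\|^{1/2}.
\end{equation}
In particular, for independent matrices $P_j\succeq0$, with high probability
\begin{equation}\label{eq:psd}
\Bigl\|\sum_j(P_j-\E P_j)\Bigr\|\lesssim\eps
\qquad\text{if }\norm{P_j}\lesssim\eps^2\text{ and }\Bigl\|\sum_j\E P_j\Bigr\|\lesssim1 .
\end{equation}

\subsection{The two intermediate theorems}

The first theorem is deterministic.

\begin{theorem}[Reduction]\label{thm:comb}
Every call to Lemma~\ref{lem:extract} in Algorithm 1 is valid, every system produced by Rule 5 is expanding, and the algorithm stops after at most $|\Omega|$ rules. If $R\ge C_3K\log n$ for a large absolute constant $C_3$, it does not abstain on any $e\in\cl_R(\Omega)$.
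\end{theorem}

\begin{theorem}[Exact recovery on an expanding system]\label{thm:sdp}
Fix an expanding system, and let Assumption~\ref{ass} hold. With high probability, $(X_\star)_{I,J}$ is the unique solution of \eqref{eq:sdp}. Moreover, the objective at any feasible $X$ exceeds the minimum by at least $n^{-O(1)}\norm{X-(X_\star)_{I,J}}_{\mathrm F}$.
\end{theorem}

When all nodes are simple, Theorem~\ref{thm:sdp} says that one weighted nuclear norm minimization suffices on any graph with minimum degree $K$ and spectral gap $\phi$.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

By Theorem~\ref{thm:comb}, it remains to show that the stored values are correct. Over all targets, the algorithm applies a deterministic list of at most $n^4$ rules. We show that each preserves correctness on an event of high probability.

By \eqref{eq:psd}, any fixed set of at least $K$ row vectors, or of at least $K$ column vectors, spans $\R^r$ with high probability. Every block has at least $K$ rows and $K$ columns. Hence a correct block $Q$ has column space $\range(U_{I_Q})$ and row space $\range(V_{J_Q})$. The extension in Rule 1 is then unique and correct. Rule 5 uses the correct subspaces and is correct by Theorem~\ref{thm:sdp}. Rules 3 and 4 compute no values.

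For Rule 2, write the Laplacian of the graph on $\Q'$ as $L=\sum_iL_i$, where $L_i$ is the contribution of row $i$. It is the Laplacian of a clique on at most $|h_i|$ nodes with weights $1/|h_i|$, so $0\preceq L_i\preceq\Id$. Lemma~\ref{lem:extract} gives $L\succeq(\phi K/64)\Id$ on $\mathbf 1^\perp$. Apply \eqref{eq:psd} on $\mathbf 1^\perp\otimes\R^r$ to the matrices $L^{-1/2}L_iL^{-1/2}\otimes u_iu_i^T$. It shows that $\sum_iL_i\otimes u_iu_i^T$ is positive definite on this space.

Now let $z$ lie in the space computed by the rule. For each $Q\in\Q'$ there is $\theta_Q\in\R^r$ with $z_i=u_i^T\theta_Q$ on $I_Q$. The vector $(\theta_Q)_Q$ is annihilated by every $L_i\otimes u_iu_i^T$, so all the $\theta_Q$ coincide. The computed space is thus $\range(U_I)$, and the columns extend uniquely and correctly. A union bound completes the proof. \qed

\section{Analysis of the Reduction}\label{sec:comb}

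\subsection{Removing weakly constrained parts}

\begin{lemma}\label{lem:tensor}
Let $F_0\subseteq[n]\times[n]$ have maximum degree at most $\Delta$ and at most $\Delta^2$ edges. Let $h=\lceil C_4\log n\rceil$ for a large absolute constant $C_4$. For generic vectors $p_i$ and $q_j$ in spaces of dimension at least $h\Delta$, the tensors $p_i\otimes q_j$, $(i,j)\in F_0$, are linearly independent.
\end{lemma}

\begin{proof}
It suffices to find one such choice of vectors. Assign the rows independently and uniformly to $\Delta$ classes. The number of edges at a class is a sum of independent terms in $[0,\Delta]$ with mean at most $\Delta$. The number of neighbors of a column in a class has mean at most one. By the Chernoff bound and a union bound, some assignment gives every class at most $h\Delta$ edges and every column at most $h$ neighbors in each class.

Give the classes mutually orthogonal subspaces of dimension $h$. Choose $p_i$ generically in the subspace of its class, and choose the $q_j$ generically. A linear relation among the tensors splits into one relation per class. Within a class, at most $h\Delta$ vectors $q_j$ occur, so the relation splits further into one per column. Each of these involves at most $h$ vectors $p_i$ and is therefore trivial.
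\end{proof}

\begin{lemma}\label{lem:drop}
Let $R\ge K+h\Delta$. Suppose that $e\in\cl_R(S)\setminus S$ and that the algorithm selects Rule 3 or 4. Then $e$ is not deleted, and $e\in\cl_R(S')$ for the resulting set $S'$.
\end{lemma}

\begin{proof}
Let $F_0\subseteq F^+$ be the edges that the rule would delete. Call the dropped vertex in Rule 3, or the light vertices of the dropped block in Rule 4, \emph{released}. Released vertices meet no position of $S'\cup(F^+\setminus F_0)$. We claim that any motion of $S'$ can be changed at the released vertices so that the forms indexed by $F_0$ take arbitrary prescribed values, and the forms indexed by the dropped block, if any, vanish.

For Rule 3, the claim holds because the at most $\Delta$ vectors at the neighbors of the vertex are linearly independent.

For Rule 4, let $(\alpha,\beta)$ be a motion of $S'$. There is a matrix $A\in\R^{R\times R}$ with
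\begin{equation}\label{eq:rigid}
\alpha_i=A^Tp_i,\qquad\beta_j=-Aq_j
\end{equation}
for all anchored rows and columns of the block. Indeed, the anchored $p_i$ are independent, as are the anchored $q_j$. In bases extending them, \eqref{eq:rigid} prescribes certain rows and columns of $A$. The prescriptions agree where they overlap, because $S'$ contains every anchored pair.

Use \eqref{eq:rigid} to redefine the motion at the light vertices. All forms indexed by the block then vanish. We remain free to add to $A$ any bilinear form $A'$ on the quotients of $\R^R$ by the anchored $p_i$ and by the anchored $q_j$. Both quotients have dimension at least $h\Delta$.

Each $(i,j)\in F_0$ joins a light vertex to a vertex outside the block, so adding $A'$ changes $\ell_{ij}$ by $\pm p_i^TA'q_j$. Since Rule 1 does not apply, an outside vertex meets at most $K$ edges of $F_0$. Thus $F_0$ has maximum degree at most $\Delta$ and at most $K\Delta$ edges. None of its endpoints is an anchored vertex of the block, so their vectors are generic in the quotients. Lemma~\ref{lem:tensor} proves the claim.

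If $e\in F_0$, the claim applied to the zero motion gives a motion of $S$ with $\ell_e=1$, which is impossible. Hence $e\notin F_0$. The claim now turns every motion of $S'$ into a motion of $S$ with the same value of $\ell_e$, and this value must be zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:comb}}

\emph{Rule 2.} The total edge weight is
\[
\sum_{|h_i|\ge2}\frac{|h_i|-1}2\ge\frac14\sum_{|h_i|\ge2}|h_i|>\frac{K|\Q|}{32},
\]
which is at least twice the total demand.

\emph{Rule 5.} Suppose that Rules 1--4 do not apply. For a block $Q$, let $s_Q$ be its number of shared vertices, and let $t_Q$ be the sum of the $F^+$-degrees of its other vertices. Failure of Rule 4 gives $s_Q+t_Q/\Delta>K$, and failure of Rule 2 gives $\sum_Qs_Q\le K|\Q|/4$. Let $\nu$ be the number of vertices that meet $F^+$ and lie in no block. Each has degree greater than $\Delta$, so
\[
2|F^+|\ge\tfrac34K\Delta|\Q|+\Delta\nu .
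\]
At least one of $|\Q|$ and $\nu$ is positive. Hence $|F^+|\ge2$, so $|F^+|\le2|F|$ and $K|\Q|+\nu\le16|F|/(3\Delta)$. At most $|F|/(4K)$ vertices meet more than $8K$ edges of $F$. The total demand is therefore at most
\[
\frac{|F|}4+K\nu+16K^2|\Q|\le\frac{|F|}4+\frac{256K}{3\Delta}|F|\le\frac{|F|}2 .
\]
Lemma~\ref{lem:extract} gives (E1), (E3), and $d_c\ge8K^2$ for compound nodes. A vertex inside a compound node has degree at most $8K$. A vertex joined to that node by $F$ lies outside the corresponding block, so it has fewer than $K$ edges into the node, because Rule 1 does not apply. This proves (E2).

\emph{Termination.} Consider $|F|+\frac12K^2|\Q|$, which starts at $|\Omega|$. Rules 1 and 3 reduce $|F|$, and Rule 2 reduces $|\Q|$. Rule 4 removes a block and adds at most $K^2/4$ positions. Rule 5 adds one block and removes at least $K^2$ positions from $F$. Every rule therefore lowers this quantity by at least one. It also follows that $|\Q|\le n^2$, so the total weights above are at most $n^4$.

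\emph{No abstention.} Rules 1, 2, and 5 can only enlarge $S$. By Lemma~\ref{lem:drop}, the relation $e\in\cl_R(S)$ is preserved throughout and $e$ is never deleted. \qed

\section{Concentration on a Fixed Graph}\label{sec:conc}

Fix an expanding system. Every statement about rows in this section has a \emph{mirror image} about columns, obtained by transposition. We write $a(i)$ and $b(j)$ for the nodes containing $i$ and $j$.

\subsection{Stresses and loads}

A \emph{load} $\h=(f,g,H)$ consists of a vector $f_i\in\R^r$ for each simple row, a vector $g_j\in\R^r$ for each simple column, and a matrix $H_c\in\R^{r\times r}$ for each compound node. Its \emph{moment} at a node is $u_if_i^T$, $g_jv_j^T$, or $H_c$, respectively. The load is \emph{balanced} if its moments, weighted by $d_c$, have the same sum over the left nodes as over the right nodes.

An array $y\in\R^{I\times J}$ has the load $\Lc y$ given by
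\begin{equation}\label{eq:load}
f_i=\frac1{d_i}\sum_jy_{ij}v_j,\qquad
g_j=\frac1{d_j}\sum_iy_{ij}u_i,\qquad
H_c=\frac1{d_c}\sum_{(i,j)\text{ meeting }c}y_{ij}u_iv_j^T .
\end{equation}
This load is balanced, since both weighted sums equal $\sum_{ij}y_{ij}u_iv_j^T$. A \emph{stress} is an array supported on $E$. A family $\Theta=(\Theta_c)$ of $r\times r$ matrices, one for each node, defines the load $[\Theta]$ with
\[
f_i=\Theta_i^Tu_i,\qquad g_j=\Theta_jv_j,\qquad H_c=\Theta_c .
\]

For vectors $f=(f_i)_{i\in I}$, let $\sn f^2$ be the largest of the numbers
\begin{equation}\label{eq:sharp}
\begin{aligned}
&\frac1{d_c}\Bigl\|\sum_{(i,j)\in E_c}f_if_i^T\Bigr\|&&\text{for nodes $c$ other than simple rows},\\
&\frac K{d_c}\Bigl\|\sum_{i:(i,j)\in E_c}f_if_i^T\Bigr\|&&\text{for compound nodes $c$ and columns $j$}.
\end{aligned}
\end{equation}
By (E1) and (E2), each number has the form $\norm{\sum_iw_if_if_i^T}$ with
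\begin{equation}\label{eq:w}
0\le w_i\le1/K,\qquad\sum_iw_i\le1 .
\end{equation}
Equivalently, $\sn f$ is the largest operator norm of the corresponding matrices with rows $\sqrt{w_i}f_i^T$. We use this form for complex vectors. For a load, put $\sn\h=\max\{\sn f,\sn g,\max_c\norm{H_c}\}$, where $f$ and $g$ are extended by zero.

Finally, form the direct sum of one copy of $\R$ for each simple left node and one copy of $\R^r$ for each compound left node. Let $x_i$ be the vector whose only nonzero component is at $a(i)$, where it equals $1$ or $u_i$, respectively. Define $x_j$ for columns in the same way. For a stress $y$, set
\[
\Yc y=\sum_{(i,j)\in E}\frac{y_{ij}}{\sqrt{d_{a(i)}d_{b(j)}}}\,x_ix_j^T .
\]
This is the dual certificate associated with $y$, written in nearly orthonormal coordinates.

\subsection{Basic estimates}

All estimates below hold with high probability. Coefficients may depend on any latent vectors that do not appear as random terms in the sum, since we can condition on those vectors.

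\begin{lemma}\label{lem:basic}
Let $A_j$, $j\in J$, be fixed matrices with $r$ columns and $n^{O(1)}$ rows.

\emph{(i)} If $\max_j\norm{A_j}$, $\|\sum_jA_jA_j^T\|$, and $\|\sum_jA_j^TA_j\|$ are all $\tO(1/K)$, then
\[
\Bigl\|\sum_jA_j(v_jv_j^T-\Id)\Bigr\|\lesssim\eps .
\]

\emph{(ii)} Let $\bar A$ be the block row whose blocks are $\bar A_b=\sum_{j\in b}A_j$. Suppose that $\norm{\bar A}\lesssim1$ and that $\|\sum_{j\in b}A_j^TA_j\|\lesssim1/K$ for every right node $b$. Suppose also that $\max_j\norm{A_j}$ and $\|\sum_jA_jA_j^T\|$, both taken over the columns in compound nodes, are $\tO(1/K)$. Then $Z=\sum_jA_jv_jx_j^T$ satisfies $\norm{ZZ^T-\bar A\bar A^T}\lesssim\eps$.
\end{lemma}

\begin{proof}
Put $Z_j=A_j(v_jv_j^T-\Id)$. Then $\norm{Z_j}\le\mu r\norm{A_j}$ and $\E Z_jZ_j^T\preceq\mu rA_jA_j^T$. Since the $v_j$ are identically distributed, for every set $J'$ we have
\begin{equation}\label{eq:var}
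\sum_{j\in J'}\E Z_j^TZ_j\preceq\E\Bigl[vv^T\Bigl(\sum_{j\in J'}A_j^TA_j\Bigr)vv^T\Bigr]\preceq\mu r\Bigl\|\sum_{j\in J'}A_j^TA_j\Bigr\|\Id .
\end{equation}
Now \eqref{eq:bern} proves (i).

In (ii), the simple columns contribute $\sum_jA_jv_jv_j^TA_j^T$ to $ZZ^T$. By \eqref{eq:psd}, this is within $\tO(\eps)$ of their contribution to $\bar A\bar A^T$. The compound parts of $Z$ and $\bar A$ differ by the sum of the matrices $Z_j$, each placed in block $b(j)$. The second variance matrix of this sum is block diagonal, and \eqref{eq:var} bounds each block. By \eqref{eq:bern}, the difference has norm $\tO(\eps)$.
\end{proof}

Let $C_i$ be fixed $r\times r$ matrices of norm at most one, and let $w$ satisfy \eqref{eq:w}. The mirror image of Lemma~\ref{lem:basic}(i), together with \eqref{eq:psd}, gives
\begin{equation}\label{eq:first}
\Bigl\|\sum_iw_i(u_iu_i^T-\Id)C_i\Bigr\|\lesssim\eps,\qquad \sn{(C_iu_i)_i}\le2 .
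\end{equation}
In particular, $\sn u\le2$ and $\sn v\le2$.

\begin{lemma}\label{lem:one}
Fix $J'\subseteq J$. Let $f=(f_i)_{i\in I}$ satisfy $\sn f\le1$ and not depend on $(v_j)_{j\in J'}$. Then the following estimates hold.
\begin{itemize}
\item[(a)] The vectors $d_i^{-1}\sum_{j\in J':(i,j)\in E}(v_jv_j^T-\Id)f_i$, indexed by simple rows, have $\sharp$-norm $\tO(\eps)$.
\item[(b)] For every compound node $c$, we have $\bigl\|d_c^{-1}\sum_{(i,j)\in E_c,\,j\in J'}u_if_i^T(v_jv_j^T-\Id)\bigr\|\lesssim\eps$.
\item[(c)] The stress $y_{ij}=f_i^Tv_j$ on $E\cap(I\times J')$ satisfies $\norm{\Yc y}\lesssim1$.
\end{itemize}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:basic} three times, with $A_j=0$ for $j\notin J'$.

(a) Fix one weight vector $w$ from \eqref{eq:sharp}. Let $G$ have the rows $\sqrt{w_i}f_i^T$ for simple $i$, so that $\norm G\le1$. Let $T_j$ be diagonal with entries $\mathbf 1_{\{(i,j)\in E\}}/d_i$. Then $\norm{T_j}\le1/K$ and $\sum_jT_j^2\preceq\Id/K$. Part (i) applies to $A_j=T_jG$.

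(b) Let $U_j$ and $G_j$ have the rows $u_i^T$ and $f_i^T$ for those $i$ with $(i,j)\in E_c$. By \eqref{eq:sharp},
\[
\norm{G_j}^2\le d_c/K,\qquad\Bigl\|\sum_jG_j^TG_j\Bigr\|\le d_c,
\]
and the same bounds hold for $U_j$ with a factor $4$. Hence the three quantities in part (i) are at most $4/K$ for $A_j=U_j^TG_j/d_c$.

(c) Let $i$ range over the neighbors of $j$. Let $B_j$ have the columns $x_i/\sqrt{d_{a(i)}}$, and let $G_j$ have the rows $f_i^T/\sqrt{d_{b(j)}}$. Then $\Yc y=\sum_jA_jv_jx_j^T$ with $A_j=B_jG_j$. The matrices $B_jB_j^T$ are block diagonal. From (E1) and \eqref{eq:sharp} we obtain
\[
\norm{B_j}^2\le\frac4K,\qquad\Bigl\|\sum_jB_jB_j^T\Bigr\|\le4,\qquad\Bigl\|\sum_{j\in b}G_j^TG_j\Bigr\|\le1,
\]
and also $\norm{G_j}^2\le1/K$ when $b(j)$ is compound. The third bound gives $\bar A_b\bar A_b^T\preceq\sum_{j\in b}B_jB_j^T$, so $\norm{\bar A}\le2$. The remaining hypotheses of part (ii) follow from $A_j^TA_j\preceq\norm{B_j}^2G_j^TG_j$ and $A_jA_j^T\preceq\norm{G_j}^2B_jB_j^T$.
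\end{proof}

\begin{lemma}\label{lem:field}
Fix $I'\subseteq I$ and $J'\subseteq J$, and put $E'=E\cap(I'\times J')$. For each left node $a$, let $C_a$ have norm at most one and not depend on the latent vectors of $I'\cup J'$. Then the stress $y_{ij}=u_i^TC_{a(i)}v_j$ on $E'$ satisfies $\norm{\Yc y}\lesssim1$ and
\[
\sn{\Lc y-[\Theta]}\lesssim\eps,\qquad\text{where}\quad\Theta_c=\frac1{d_c}\sum_{(i,j)\in E_c\cap E'}C_{a(i)} .
\]
\end{lemma}

\begin{proof}
Put $f_i=C_{a(i)}^Tu_i$ on $I'$ and $f_i=0$ elsewhere. By \eqref{eq:first}, $\sn f\le2$. Lemma~\ref{lem:one}(c) bounds $\Yc y$, and part (a) handles the simple rows. At a compound node, part (b) replaces $v_jv_j^T$ by $\Id$, and \eqref{eq:first} then replaces $u_iu_i^T$ by $\Id$. At a simple column $j\in J'$, the load is $(\Theta_j+\Xi_j)v_j$, where $\norm{\Xi_j}\lesssim\eps$ by \eqref{eq:first}. The $\Xi_j$ do not depend on $(v_j)_{j\in J'}$, so the mirror image of \eqref{eq:first} gives $\sn{(\Xi_jv_j)_j}\lesssim\eps$.
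\end{proof}

\begin{lemma}\label{lem:spec}
The stress $y^0_{ij}=u_i^Tv_j$ on $E$ satisfies $\sigma_{r+1}(\Yc y^0)\le1-\phi+\tO(\eps)$.
\end{lemma}

\begin{proof}
Apply the proof of Lemma~\ref{lem:one}(c) with $f=u$ and $J'=J$. It shows that the squared singular values of $\Yc y^0$ are within $\tO(\eps)$ of those of
\[
\bar A^T=\sum_i(\omega_i\otimes\Id)u_ix_i^T,\qquad\omega_i=\Bigl(m_{ib}\big/\sqrt{d_{a(i)}d_b}\Bigr)_b .
\]
By \eqref{eq:deg} and the Cauchy--Schwarz inequality,
\[
\norm{\omega_i}^2\le\frac{d_i}{Kd_{a(i)}},\qquad\omega_i\omega_i^T\preceq\frac{d_i}{d_{a(i)}}\diag\Bigl(\frac{m_{ib}}{d_b}\Bigr)_b .
\]
In a compound node, $d_i/d_{a(i)}\le1/K$. Moreover, $\sum_{i\in a}\omega_i$ is row $a$ of $W$, and $\norm W=1$. Hence the mirror image of Lemma~\ref{lem:basic}(ii) applies to the matrices $\omega_i\otimes\Id$ and gives $\norm{\bar A^T\bar A-W^TW\otimes\Id}\lesssim\eps$. Finally, $\sigma_{r+1}(W\otimes\Id)=\sigma_2(W)\le1-\phi$.
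\end{proof}

\section{Dual Certificate and Exact Recovery}\label{sec:cert}

\subsection{Layers}

Let $k=\lceil C_1\log n\rceil$, where the large absolute constant $C_1$ is chosen before $C_0$, and let $N=10k^2$. We partition the vertices into $N$ \emph{layers}. Let $E^{st}$ be the set of edges whose row is in layer $s$ and whose column is in layer $t$. The \emph{nodes of layer $t$} are its simple nodes together with all compound nodes.

\begin{lemma}\label{lem:layers}
There is a partition with the following properties. Each simple node $c$ has $(1+\tO(\eps))d_c/N$ neighbors in each layer. Each compound node $c$ meets $(1+\tO(\eps))d_c/N^2$ edges of each $E^{st}$. For every $t$, the multigraph that $E^{tt}$ induces on the nodes of layer $t$ has spectral gap at least $\phi/2$.
\end{lemma}

\begin{proof}
Assign the vertices independently and uniformly. The counts follow from the scalar Bernstein inequality and $K^{-1/2}\le\eps$. For a compound node, expose first the columns and then the rows; by (E2), each vertex contributes at most $d_c/K$.

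For the gap, apply Lemma~\ref{lem:spec} to the rank-one latent vectors $\sqrt N\,\mathbf 1_{\{\text{the vertex is in layer }t\}}$. Their error parameter is $\sqrt{N/K}\lesssim\eps$. The resulting matrix $\Yc y^0$ has entries $m^t_{ab}\sqrt{\kappa_a\kappa_b/(d_ad_b)}$. Here $m^t_{ab}$ counts edges of $E^{tt}$, and $\kappa_c$ is $N$ for simple nodes and $N^2$ for compound nodes. Apart from zero rows and columns, this is the normalized adjacency matrix of the induced multigraph, multiplied on both sides by diagonal matrices with entries $1+\tO(\eps)$.
\end{proof}

Fix such a partition; it does not depend on the latent vectors. Form $k$ disjoint \emph{groups}, each consisting of $k$ layers. The groups use one tenth of the layers.

\subsection{Golfing with fresh vertices}

\begin{lemma}\label{lem:golf}
Let $\h$ be a balanced load that vanishes at the simple nodes of group $l$ and is a function of the latent vectors outside group $l$. With high probability there is a stress $y$ such that
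\[
\sn{\h-\Lc y}\le2^{-k}\sn\h,\qquad\norm{\Yc y}\lesssim\sn\h .
\]
\end{lemma}

\begin{proof}
Normalize $\sn\h=1$, write $\h=(f,g,H)$, and let $t$ be a layer of the group. We use this layer to halve the load.

\emph{Step 1: move the load to layer $t$.} For a simple row $i$ with $d_i^t$ neighbors in layer $t$, put $\tilde f_i=(d_i/d_i^t)f_i$. Put $\tilde f_i=0$ for other rows. Then $\sn{\tilde f}\lesssim1$. Define $\tilde g$ in the same way, and consider the stress
\[
y'_{ij}=\tilde f_i^Tv_j\,\mathbf 1_{\{j\text{ in layer }t\}}+u_i^T\tilde g_j\,\mathbf 1_{\{i\text{ in layer }t\}} .
\]
For right nodes $b$ and left nodes $a$, put
\[
\Psi_b=\frac1{d_b}\sum_{\substack{(i,j)\in E_b\\ j\text{ in layer }t}}u_i\tilde f_i^T,\qquad
\Psi_a=\frac1{d_a}\sum_{\substack{(i,j)\in E_a\\ i\text{ in layer }t}}\tilde g_jv_j^T .
\]
These matrices have norm $\tO(1)$ by \eqref{eq:sharp} and Cauchy--Schwarz. They do not depend on the latent vectors of layer $t$, because $\tilde f$ and $\tilde g$ vanish there.

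Let $\Theta_c=H_c-\Psi_c$ at compound nodes and $\Theta_c=-\Psi_c$ at simple nodes. Thus $\Theta$ is supported on the nodes of layer $t$. Parts (a) and (b) of Lemma~\ref{lem:one} control the load of $y'$, and part (c) controls its norm. Together with their mirror images they give
\[
\sn{\h-\Lc y'-[\Theta]}\lesssim\eps,\qquad\norm{\Yc y'}\lesssim1 .
\]
Furthermore, $\sum_bd_b\Psi_b=\sum_id_iu_if_i^T$ and $\sum_ad_a\Psi_a=\sum_jd_jg_jv_j^T$. Since $\h$ is balanced,
\begin{equation}\label{eq:bal}
\sum_ad_a\Theta_a=\sum_bd_b\Theta_b .
\end{equation}

\emph{Step 2: cancel it by a flow.} We use electrical routing on an expander; compare \cite{KM}. Let $P$ be the lazy random walk on the multigraph induced by $E^{tt}$, and let $d_c^t$ denote its degrees. Set
\[
\psi_c=\pm\frac{d_c}{d_c^t}\Theta_c,\qquad C_c=\pm\frac12\sum_{m\ge0}(P^m\psi)_c,
\]
with the sign $+$ on left nodes and $-$ on right nodes. By \eqref{eq:bal}, $\psi$ has stationary mean zero. Testing against pairs of unit vectors and using the spectral gap gives
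\[
\norm{(P^m\psi)_c}\le\min\{1,\,2n(1-\phi/4)^m\}\max_{c'}\norm{\psi_{c'}} .
\]
Hence $\norm{C_c}\lesssim1$. Applying $\Id-P$ to the series shows that, for every node $c$,
\[
\sum_{(i,j)\in E_c\cap E^{tt}}\bigl(C_{a(i)}+C_{b(j)}\bigr)=d_c\Theta_c .
\]
The $C_c$ do not depend on the latent vectors of layer $t$. By Lemma~\ref{lem:field} and its mirror image, the stress $y''_{ij}=u_i^T(C_{a(i)}+C_{b(j)})v_j$ on $E^{tt}$ satisfies $\sn{\Lc y''-[\Theta]}\lesssim\eps$ and $\norm{\Yc y''}\lesssim1$.

\emph{Step 3: iterate.} The residual $\h-\Lc(y'+y'')$ is balanced and has $\sharp$-norm $\tO(\eps)\le\frac12$. The two stresses vanish on all edges meeting the unused layers of the group. Hence the residual vanishes at the simple nodes of those layers and does not depend on their latent vectors. This holds on every outcome, so the construction can be repeated with each of the $k$ layers in turn. Summing the stresses proves the lemma.
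\end{proof}

At a polynomial cost, the independence hypothesis can be removed.

\begin{lemma}\label{lem:onto}
With high probability, every balanced load $\h$ equals $\Lc y$ for a stress with $\norm{\Yc y}\lesssim n^{C_2}\sn\h$. The absolute constant $C_2$ does not depend on $C_1$.
\end{lemma}

\begin{proof}
In this proof, all exponents $O(1)$ are independent of $C_1$. Let $\mathcal V_l$ be the space of balanced loads that vanish at the simple nodes of group $l$. It is determined by the latent vectors outside that group, so Lemma~\ref{lem:golf} applies to each member of an orthonormal basis. The Euclidean norm and the $\sharp$-norm are equivalent up to factors $n^{O(1)}$. By linearity, every $\h\in\mathcal V_l$ has a stress with
\begin{equation}\label{eq:approx}
\sn{\h-\Lc y}\le n^{O(1)}2^{-k}\sn\h,\qquad\norm{\Yc y}\lesssim n^{O(1)}\sn\h .
\end{equation}

Now let $\h$ be any balanced load. Let $\h'$ be its restriction to the simple nodes of group 1, and let $\Xi$ be the weighted sum of the left moments of $\h'$ minus that of its right moments. Put
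\[
G=\sum_{\substack{i\text{ simple}\\ \text{outside groups }1,2}}d_iu_iu_i^T+\sum_{a\text{ compound left}}d_a\Id .
\]
By Lemma~\ref{lem:layers}, the rows of each layer have total degree $(1+\tO(\eps))|E|/N$. Hence \eqref{eq:deg} and \eqref{eq:first} give $G\succeq\frac12|E|\Id$. Let $\Theta$ equal $G^{-1}\Xi$ on the nodes appearing in $G$ and zero elsewhere. Then $\h''=\h'-[\Theta]$ lies in $\mathcal V_2$, and $\h-\h''$ lies in $\mathcal V_1$. Both have norm at most $n^{O(1)}\sn\h$.

Thus \eqref{eq:approx} holds for all balanced loads, with $y$ depending linearly on $\h$. For large $C_1$, its first factor is at most $\frac12$. Iterating on the residual and summing the geometric series gives an exact solution.
\end{proof}

\subsection{The polar factor}

After applying fixed rotations to the latent vectors, we may assume that $\Sigma=\diag(\varsigma_1,\dots,\varsigma_r)\succ0$. The next lemma describes the polar factor, with bounds that do not depend on $\Sigma$.

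\begin{lemma}\label{lem:polar}
Let $\delta_0=c/\log^2(2r)$ for a small absolute constant $c>0$. There is a holomorphic function $\Lambda(\Gamma,\Gamma')$ of complex symmetric matrices with $\delta:=\max\{\norm{\Gamma-\Id},\norm{\Gamma'-\Id}\}<\delta_0$ such that
\[
\Lambda^T\Gamma\Lambda=\Gamma',\qquad\norm{\Lambda-\Id}=O(\delta\log(2r)).
\]
For real arguments, $\Lambda$ is real and $\Lambda^{-1}\Sigma$ is symmetric positive definite.
\end{lemma}

\begin{proof}
Let $\mathcal S$ multiply entry $(a,b)$ of a matrix by $\varsigma_a/(\varsigma_a+\varsigma_b)$. This number equals $\Pr\{\varsigma_a\zeta>\varsigma_b\zeta'\}$ for independent standard exponential variables $\zeta,\zeta'$. For fixed $\zeta,\zeta'$, the corresponding zero-one matrix is, up to permutations, a submatrix of a triangular pattern of order $2r$. Triangular truncation of that order has norm $O(\log(2r))$ with respect to the operator norm \cite{KP}. Hence $\mathcal S$ has norm at most $\vartheta=O(\log(2r))$.

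For symmetric $B$, the matrix $T=\mathcal S(B)$ satisfies $T+T^T=B$, and $T\Sigma$ is symmetric. With $\Lambda=\Id+T$, the equation $\Lambda^T\Gamma\Lambda=\Gamma'$ becomes
\[
B=(\Gamma'-\Id)-\Lambda^T(\Gamma-\Id)\Lambda-T^TT .
\]
When $\vartheta^2\delta$ is small, the right side is a contraction of the set of symmetric matrices with $\norm B\le4\delta$. Its iterates from zero are polynomials in $\Gamma,\Gamma'$ with real coefficients, and they converge uniformly. Their limit defines $\Lambda$.

For real arguments, $\Sigma^{-1/2}(\Lambda\Sigma)\Sigma^{-1/2}$ is symmetric and similar to $\Lambda$. Its eigenvalues are positive because $\norm{\Lambda-\Id}<1$. Thus $\Lambda\Sigma\succ0$, and $\Lambda^{-1}\Sigma=\Sigma(\Lambda\Sigma)^{-1}\Sigma\succ0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sdp}}

\emph{Step 1: an analytic family of residuals.} Let $z\in\mathbb C^k$ satisfy $|z_l|\le4$ for all $l$. Give the layers of group $l$ the weight $z_l$, and give all other layers the weight one. Let $z(i)$ and $z(j)$ be the weights of the layers containing $i$ and $j$. Let $\bar z$ be the average of the $N$ weights, so that $|\bar z-1|\le\frac12$. Define
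\[
\Gamma_U=\frac1{|E|}\sum_{i\in I}z(i)d_iu_iu_i^T,\qquad
\Gamma_a=\frac1{d_a}\sum_{i\in a}z(i)d_iu_iu_i^T\quad(a\text{ compound}),
\]
and define $\Gamma_V$ and $\Gamma_b$ in the same way. Apply \eqref{eq:first} and Lemma~\ref{lem:layers} to each layer. They show that all these matrices are within $\tO(\eps)$ of $\bar z\Id$, uniformly in $z$. Hence $\Lambda=\Lambda(\Gamma_U/\bar z,\Gamma_V/\bar z)$ is defined and satisfies $\norm{\Lambda-\Id}\lesssim\eps$.

Define the target load $\mathbf t(z)$ by
\[
f_i=z(i)\Lambda^Tu_i,\qquad H_a=\Gamma_a\Lambda,\qquad g_j=z(j)\Lambda^{-T}v_j,\qquad H_b=\Lambda^{-T}\Gamma_b .
\]
Its two weighted sums of moments are $|E|\Gamma_U\Lambda$ and $|E|\Lambda^{-T}\Gamma_V$, so it is balanced. Put
\[
y^0(z)_{ij}=\frac{z(i)z(j)}{\bar z}\,u_i^Tv_j\quad\text{on }E,\qquad\h(z)=\mathbf t(z)-\Lc y^0(z).
\]
Apply Lemma~\ref{lem:field} with $C_a=\Id$ to each $E^{st}$, and sum using Lemma~\ref{lem:layers}. This shows that $\Lc y^0(z)$ is within $\tO(\eps)$ of the load with components $z(i)u_i$, $z(j)v_j$, and $\bar z\Id$. The same is true of $\mathbf t(z)$. Thus $\h(z)$ is balanced, holomorphic in $z$, and satisfies
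\[
\eta:=\sup_z\sn{\h(z)}\lesssim\eps .
\]
When $z_l=0$, it vanishes at the simple nodes of group $l$ and does not depend on the latent vectors of that group.

\emph{Step 2: splitting the residual.} Let $\partial_l$ denote the value at $z_l=1$ minus the value at $z_l=0$. Telescoping, as in the Hoeffding decomposition, gives
\[
\h(\mathbf 1)=\sum_{l=1}^k\h_l+\partial_1\cdots\partial_k\h,\qquad
\h_l=\partial_1\cdots\partial_{l-1}\h\,\big|_{z_l=0,\ z_{l+1}=\dots=z_k=1}.
\]
By the Schwarz lemma, a holomorphic function $\varphi$ on the disc of radius $4$ with values in a normed space satisfies $\norm{\varphi(1)-\varphi(0)}\le\frac12\sup\norm\varphi$. Therefore
\[
\sn{\h_l}\le2^{1-l}\eta,\qquad\sn{\partial_1\cdots\partial_k\h}\le2^{-k}\eta .
\]
Each $\h_l$ is real and satisfies the hypotheses of Lemma~\ref{lem:golf} for group $l$. (Set $\h_l=0$ on outcomes where a required value of $\Lambda$ is undefined. This event also does not depend on group $l$.)

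Apply Lemma~\ref{lem:golf} to every $\h_l$. What remains of $\h(\mathbf 1)$ is balanced and has norm at most $3\cdot2^{-k}\eta$. Apply Lemma~\ref{lem:onto} to it, with $C_1$ large enough that $2^k\ge n^{C_2}$. Adding all the resulting stresses to $y^0=y^0(\mathbf 1)$ gives a stress $y$ with
\begin{equation}\label{eq:cert}
\Lc y=\mathbf t(\mathbf 1),\qquad\norm{\Yc y-\Yc y^0}\lesssim\eps .
\end{equation}
From now on, $z=\mathbf 1$.

\emph{Step 3: the certificate.} Put $\tilde U=D^{1/2}U_I$, $\tilde V=D'^{1/2}V_J$, and $M=\tilde U\Sigma\tilde V^T$. Let $B$ have the rows $\sqrt{d_i/d_{a(i)}}\,x_i^T$, and let $\Pi$ be the orthogonal projector onto its range. Define $B'$ and $\Pi'$ for columns. The subspace constraints in \eqref{eq:sdp} say that the weighted matrix is unchanged by left multiplication by $\Pi$ and right multiplication by $\Pi'$. Also, $\Pi\tilde U=\tilde U$ and $\Pi'\tilde V=\tilde V$.

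For an array $\xi$, write $Y(\xi)=\Pi D^{-1/2}\xi D'^{-1/2}\Pi'$. By \eqref{eq:load}, the blocks of $B^TY(\xi)\tilde V$ are $\sqrt{d_i}f_i^T$ and $\sqrt{d_a}H_a$, where $\Lc\xi=(f,g,H)$. The mirror identity holds for columns. Hence $\Lc\xi$ determines $Y(\xi)\tilde V$ and $Y(\xi)^T\tilde U$. For $Y=Y(y)$, the first relation in \eqref{eq:cert} reads
\begin{equation}\label{eq:sing}
Y\tilde V=\tilde U\Lambda,\qquad Y^T\tilde U=\tilde V\Lambda^{-1}.
\end{equation}

The matrix $B^TB$ is block diagonal with blocks $1$ and $\Gamma_a$, so it is within $\tO(\eps)$ of the identity. The same holds for $B'$. For every stress $\xi$ we have $\Yc\xi=B^TY(\xi)B'$, so the singular values of $Y(\xi)$ and $\Yc\xi$ agree up to factors $1+\tO(\eps)$. Lemma~\ref{lem:spec} and \eqref{eq:cert} now give $\sigma_{r+1}(Y)\le1-\phi/2$.

By \eqref{eq:sing}, the ranges of $\tilde U$ and $\tilde V$ are $r$-dimensional singular subspaces of $Y$ with singular value one. Thus $Y=O+Y_\perp$, where $O$ is a partial isometry between these ranges, $Y_\perp$ acts between their orthogonal complements, and $\norm{Y_\perp}\le1-\phi/2$. Moreover, $O^TM=\tilde V\Lambda^{-1}\Sigma\tilde V^T\succeq0$ by Lemma~\ref{lem:polar}. Hence $O$ is the polar factor of $M$.

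\emph{Step 4: uniqueness and growth.} Let $X$ be feasible, and put $Z=D^{1/2}XD'^{1/2}-M$. Then $Z=\Pi Z\Pi'$ and $Z$ vanishes on $E$. Consequently, $\langle Y(\xi),Z\rangle=0$ for every stress $\xi$. Let $Z_\perp$ be the compression of $Z$ to the orthogonal complements of $\range(\tilde U)$ and $\range(\tilde V)$, and let $Z_T=Z-Z_\perp$. The subgradient inequality for the nuclear norm gives
\begin{equation}\label{eq:growth}
\norm{M+Z}_*-\norm M_*\ge\langle O,Z\rangle+\norm{Z_\perp}_*=\norm{Z_\perp}_*-\langle Y_\perp,Z_\perp\rangle\ge\frac\phi2\norm{Z_\perp}_* .
\end{equation}

We also have $Z_T=\Pi Z_T\Pi'$. By Lemma~\ref{lem:onto}, there is a stress $\xi$ with the same load as the array $D^{1/2}Z_TD'^{1/2}$ and with $\norm{Y(\xi)}\le n^{O(1)}\norm{Z_T}_{\mathrm F}$. Then $Y(\xi)\tilde V=Z_T\tilde V$ and $Y(\xi)^T\tilde U=Z_T^T\tilde U$. Hence
\[
0=\langle Y(\xi),Z\rangle=\norm{Z_T}_{\mathrm F}^2+\langle Y(\xi),Z_\perp\rangle ,
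\]
which gives $\norm{Z_T}_{\mathrm F}\le n^{O(1)}\norm{Z_\perp}_*$. Together with \eqref{eq:growth}, this proves both assertions. \qed

\section{Concluding Remarks}

For matrices with independent incoherent factors, efficient exact completion needs no randomness in the observed positions. On every pattern, an entry can be computed in rank $r$ as soon as it is generically determined in rank $\mu r\log^Cn$. As a consequence, a number of samples linear in $n$ and $r$, up to logarithms, suffices for exact recovery on most of the mass of any sampling distribution.

Three questions remain. First, we have not optimized the exponent $C$ or the running time, and we do not know whether a constant factor in the rank suffices. Second, the result is noiseless. Errors may accumulate along a long chain of blocks, and the best stability bound for a given pattern is open. Third, the proof uses independence of the latent vectors. It would be interesting to replace this by a random permutation of the rows and columns of a fixed incoherent matrix.

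\appendix

\section{Lower bound for every pattern}\label{app:lower}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Absorb $\Sigma$ into $U$; the pair $(U,V)$ still has a density. Choose $\Omega_0\subseteq\Omega$ whose forms are a basis of the span of those of $\Omega$ in rank $r$. The forms indexed by $\Omega_0\cup\{e\}$ are independent. Hence the polynomial map from $(U,V)$ to the entries on $\Omega_0\cup\{e\}$ is a submersion outside a null set, and these entries have a joint density.

By the Jacobian criterion, each entry on $\Omega$ is algebraic over the entries on $\Omega_0$. For almost every value of the latter, there are thus only finitely many possible observation vectors, and so only finitely many possible outputs. By Fubini's theorem, $(X_\star)_e$ equals one of these outputs with probability zero.
\end{proof}

\section{Expander extraction and computational complexity}\label{app:impl}

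\begin{proof}[Proof of Lemma~\ref{lem:extract}]
Maintain a partition of the surviving nodes, and measure degrees and volumes inside its parts. Whenever a node has degree less than its demand, remove it. These removals discard weight less than $\sum_c\delta_c\le w/2$ in total.

Suppose that no node can be removed and that some part has spectral gap less than $\phi$. Cheeger's inequality gives a subset $T$ of that part, of at most half its volume, whose cut has weight at most $\sqrt{2\phi}\operatorname{vol}(T)$. Split the part along this cut. A node belongs to such a set $T$ at most $1+\log_2(2w)$ times, since the volume of its part halves each time and is at least one before each cut. The cuts therefore discard weight at most
\[
2w\sqrt{2\phi}\,\bigl(1+\log_2(2w)\bigr)\le w/4
\]
when $c_0$ is small. Hence some part survives to the end, and it has the stated properties. The slack in this bound allows the eigenvalues and Cheeger cuts to be computed to within constant factors, which takes deterministic polynomial time.
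\end{proof}

Finally, suppose that the entries of $X_\star$ are rationals of bit length at most $L$, and work on the event of Theorem~\ref{thm:main}. Every stored value is an entry of $X_\star$, so bit lengths do not grow from one rule to the next. Rules 1 and 2 use exact rational linear algebra.

In Rule 5, the feasible set is an explicit rational affine space, and the solution has norm at most $n2^L$. The objective is convex and Lipschitz, and it can be evaluated to any given number of bits in polynomial time. The ellipsoid method \cite{GLS} therefore finds, in time $\operatorname{poly}(n,L)$, a feasible point whose objective is within $n^{-O(1)}2^{-2L-2}$ of the minimum. By the growth bound in Theorem~\ref{thm:sdp}, each of its entries is within $2^{-2L-2}$ of the true value, which continued fractions then recover exactly. There are at most $n^4$ rules over all targets, so the total time is $\operatorname{poly}(n,L)$.

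\end{document}
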